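\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sT}{\mathsf T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}

\title[A sharp dimension criterion for random diffeomorphisms]{A sharp dimension criterion for absolute continuity of stationary measures of random diffeomorphisms}
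\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random walks by diffeomorphisms of a $d$-manifold, compact or equipped with a Margulis function, that expand every covector with positive probability. If the walk preserves volume, every ergodic stationary measure of Hausdorff dimension at least $d-1$ is the normalized volume. For $d\ge3$ this threshold cannot be lowered. Without volume preservation, an invariant measure with Lebesgue conditionals along a spanning family of stable manifolds has a smooth positive density. No gap in the Lyapunov spectrum is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a compactly supported probability measure on the diffeomorphism group of a connected manifold $M$ of dimension $d$, and suppose that a Margulis function keeps the random walk from escaping to infinity. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH26} gave a criterion for a probability measure $\nu$ to be smooth, fully supported and ergodic, and hence to be the normalized volume when the walk preserves volume. Besides non-concentration of the stable directions, they make three hypotheses: the Lyapunov spectrum has uniform gaps, $\nu$ is invariant under every generator, and $\nu$ has Lebesgue conditionals along stable manifolds.

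We first remove the gaps (Theorem~\ref{thm:A}). Our main result, Theorem~\ref{thm:B}, shows that for volume-preserving walks invariance can be dropped as well, and the hypothesis on conditionals can be weakened to a bound on dimension: \emph{an ergodic stationary measure of Hausdorff dimension at least $d-1$ is the normalized volume}. The number $d-1$ is optimal for every $d\ge3$ (Proposition~\ref{prop:sharp}). On compact manifolds there are versions for walks not assumed to preserve volume.

\paragraph{Expansion of covectors.}
Our only hyperbolicity assumption is that each nonzero covector grows exponentially with positive probability. It follows from the assumptions of \cite{BEFRH26}. On a compact manifold it is the coexpansion on average of DeWitt and Dolgopyat \cite{DD}. It allows zero and multiple exponents, as well as invariant subbundles that are not expanded.

\paragraph{The threshold.}
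We distribute the codimension of $\nu$ among the Oseledets spaces and prove a dichotomy (Theorem~\ref{thm:dich}): either the stable spaces together have codimension at least $1$, or all the other spaces have codimension $0$. For a volume-preserving walk, an entropy formula turns the first case into total codimension greater than $1$, and the second into full dimension. An $L^2$ estimate then leads from full dimension to absolute continuity (Section~\ref{sec:full}), and from there to smoothness (Section~\ref{sec:reg}).

\paragraph{Relation to other works.}
On compact manifolds, \cite{DD} gives an essential spectral gap on Sobolev spaces for volume-preserving coexpanding walks. DeWitt, Dolgopyat and Zhang \cite{DDZ} prove ergodicity of volume under an additional gap hypothesis. A spectral gap identifies stationary measures of dimension above $d-\ve$, with $\ve$ depending on the walk. This is the last step in the classification by B\'enard and Zhang \cite{BZ}, who reach such dimensions under gap and pinching conditions. The classification in \cite{BEFRH25} assumes expansion in all dimensions and no zero exponents; for surfaces see \cite{BRH17}. These classifications give more than we do under their stronger hypotheses. The examples in Section~\ref{sec:ex} show that they fail under ours.

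Several of our tools adapt known ideas. The $L^2$ estimates follow the mechanism of \cite{DD}, and \S\ref{ss:smooth} is modeled on the radial point estimates of Melrose \cite{Me}. The product structure and entropy formula in \S\ref{ss:limit} are weak, scale-averaged relatives of results in \cite{LY,BPS,BL,BRH26} and of the product lemma of \cite{EK}. Comparing different futures is the basic device of the drift arguments in \cite{BQ,BRH17,BEFRH25}, and our dichotomy plays the role of their extra invariance. Appendix~\ref{app:inv} adapts Hochman's proof of his inverse theorem for entropy \cite{Ho}. The argument of \S\ref{ss:divcurl} is a discrete form of the div--curl lemma of Murat and Tartar \cite{Mu}.

\section{Assumptions and results}

\subsection{Assumptions on the total space}
Let $M$ be a connected Riemannian manifold of dimension $d\ge2$ without boundary. Let $\mu$ be a probability measure on $\Diff^\infty(M)$ whose support is compact in the compact-open $C^\infty$ topology. The letters $\omega_i$ are independent with law $\mu$, and we write
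\[
f^n=\omega_{n-1}\circ\dots\circ\omega_0,\qquad x_n=f^nx,\qquad Pu=\int u\circ f\,d\mu(f).
\]
The Jacobian of $f$ for the Riemannian volume $\vol$ is $Jf$. The walk is \emph{conservative} if $Jf=1$ for all $f\in\supp\mu$. A measure is \emph{invariant} if every $f\in\supp\mu$ preserves it. We assume throughout:

\begin{itemize}
\item[(G)] There are a proper continuous function $h\colon M\to[1,\infty)$ and positive constants $c<1$, $b$, $A$ such that $Ph\le ch+b$ and the following holds with $\Theta=(2h)^A$. Each $x$ has a smooth chart $e_x$ on the ball of radius $1/\Theta(x)$ in $T_xM$, with $e_x(0)=x$ and $D_0e_x=\mathrm{Id}$, in which the metric has $C^1$ norm at most $\Theta(x)$. On the image of $e_x$, the norms of $Dg$, $(Dg)^{-1}$ and $\nabla Dg$ are at most $\Theta(x)$ whenever $g$ or $g^{-1}$ lies in $\supp\mu$.
\end{itemize}

If $M$ is compact we take $h=1$. In general (G) follows from the assumptions of \cite[\S2.1]{BEFRH26}, where the same quantities are bounded by powers of a systole function dominated by a power of $h$.

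With $b_1=b/(1-c)$ we have $P^nh\le c^nh+b_1$, so every stationary probability measure satisfies $\int h\,d\nu\le b_1$. The chain rule gives the following distortion bound for $n\in\mathbb Z$.
\begin{itemize}
\item[(D)] Suppose that the sum of $\log\Theta(x_i)$ over $i$ between $0$ and $n$ is at most $\Sigma$. Then $e_{x_n}^{-1}f^ne_x$ is defined on the ball of radius $e^{-C\Sigma}$. There its first two derivatives, and the inverse of the first, are bounded by $e^{C\Sigma}$.
\end{itemize}

\subsection{Dynamical assumptions}
A diffeomorphism acts on a covector $\xi\in T_x^*M$ by $f\xi=\xi\circ(D_xf)^{-1}$. We assume:
\begin{itemize}
\item[(E)] For every covector $\xi\ne0$, with positive probability $\limsup_n\frac1n\log|f^n\xi|>0$.
\end{itemize}

A measurable field of subspaces $W(\omega,x)\subset T_xM$ \emph{spans} if, for $\nu$-a.e.\ $x$, no hyperplane contains $W(\omega,x)$ for almost every $\omega$. We say that $\nu$ has \emph{Lebesgue conditionals along $W$} if for almost every $\omega$ we can write $\nu=\int\nu_t\,dt$, where $\nu_t$ is absolutely continuous on a $C^1$ submanifold whose tangent space at $\nu_t$-a.e.\ $x$ is $W(\omega,x)$.

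\begin{remark}[Stable spaces and covectors]\label{rmk:span}
A covector that annihilates the Oseledets stable space does not grow exponentially. So under (E) the stable spaces of every stationary measure span.

Conversely, under the hypotheses of the main theorem of \cite{BEFRH26}, the partial stable manifolds exist almost surely at every point, and their tangent spaces are contracted exponentially \cite[\S3]{BEFRH26}. With positive probability such a tangent space is not contained in a given hyperplane \cite[\S5]{BEFRH26}. These spaces therefore span, and the inequality $|\xi(v)|\le|f^n\xi|\,|Df^nv|$ gives (E).
\end{remark}

\subsection{Main theorems}
By Remark~\ref{rmk:span}, the first result contains the main theorem of \cite{BEFRH26}.

\begin{theorem}[Smoothness without gaps]\label{thm:A}
Assume {\rm(G)} and {\rm(E)}. Let $\nu$ be an invariant probability measure with Lebesgue conditionals along a field that spans. Then:
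\begin{itemize}
\item[\rm(i)] $\nu$ has a smooth, nowhere vanishing density;
\item[\rm(ii)] $\nu$ is ergodic, and is the only absolutely continuous invariant probability measure;
\item[\rm(iii)] if the walk is conservative, then $\vol(M)<\infty$ and $\nu=\vol/\vol(M)$.
\end{itemize}
\end{theorem}

The Hausdorff dimension of $\nu$ is
\[
\dim\nu=\operatorname*{ess\,inf}_x\ \liminf_{r\to0}\frac{\log\nu(B(x,r))}{\log r}.
\]

\begin{theorem}[Dimension criterion]\label{thm:B}
Assume {\rm(G)} and {\rm(E)}, and suppose that the walk is conservative or that $M$ is compact. Let $\nu$ be an ergodic stationary probability measure. Then $\nu$ is invariant and satisfies {\rm(i)--(iii)} in each of the following cases.
\begin{itemize}
\item[\rm(a)] $\dim\nu\ge d-1$ and $\iint\log Jf\,d\nu\,d\mu\ge0$. The second condition is automatic for conservative walks.
\item[\rm(b)] $\nu$ is invariant and $\dim\nu=d$.
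\item[\rm(c)] $\nu$ is invariant, the walk generated by the inverse maps also satisfies {\rm(E)}, and $\dim\nu>d-2$.
\end{itemize}
In {\rm(a)} it is enough that $\dim\nu>d-1-\lambda_-/\lambda_1$, where $\lambda_1$ is the top Lyapunov exponent of $\nu$ and $-\lambda_-$ is its negative exponent closest to $0$.
\end{theorem}

We do not know whether Theorem~\ref{thm:B} holds for nonconservative walks on noncompact manifolds. The restriction is used only in Section~\ref{sec:full}.

\begin{proposition}[Sharpness]\label{prop:sharp}
For each item below there are a finitely supported walk satisfying {\rm(E)} on a compact $d$-manifold and an ergodic invariant measure $\nu$ with the stated properties.
\begin{itemize}
\item[\rm(1)] For $d\ge3$ and $\ve>0$: the walk is conservative and $d-1-\ve<\dim\nu<d-1$.
\item[\rm(2)] For $d\ge4$: the walk is conservative and symmetric, and $\dim\nu=d-2$.
\item[\rm(3)] For $d\ge3$: $\dim\nu=d-1$.
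\end{itemize}
\end{proposition}

Thus the thresholds in (a) and (c) are optimal, and the Jacobian condition in (a) cannot be omitted.

\section{Regularity of invariant densities}\label{sec:reg}

\begin{proposition}[Regularity]\label{prop:reg}
Under {\rm(G)} and {\rm(E)}, every absolutely continuous invariant probability measure satisfies {\rm(i)--(iii)} of Theorem~\ref{thm:A}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A finite measure $\nu$ on $\R^d$ has a measurable field of subspaces $V(x)$, its decomposability bundle, with two properties. First, if $\nu=\int\nu_t\,dt$ with $\nu_t$ absolutely continuous on a $C^1$ submanifold $N_t$, then $T_xN_t\subset V(x)$ for a.e.\ $t$ and $\nu_t$-a.e.\ $x$ \cite[\S2]{AM}. Second, if $V(x)=\R^d$ almost everywhere, then $\nu$ is absolutely continuous. Indeed, every Lipschitz function is then differentiable $\nu$-a.e.\ \cite[Theorem~1.1]{AM}, and this forces absolute continuity \cite[Theorem~1.14]{DPR}.

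Apply this in charts. By Fubini's theorem, for $\nu$-a.e.\ $x$ the space $V(x)$ contains $W(\omega,x)$ for almost every $\omega$, so $V(x)=\R^d$. Now use Proposition~\ref{prop:reg}.
\end{proof}

\subsection{Tame trajectories}
Call $(\omega,x)$ \emph{$n$-tame} if $\sum_{i=0}^n\sqrt{h(x_i)}\le C_1n$. On such trajectories (D) holds with $\Sigma=O(n)$. The next lemma is proved in Appendix~\ref{app:prob}.

\begin{lemma}[Expansion on tame trajectories]\label{lem:tame}
There are $C_1\ge2$, $C$ and $\chi\in(0,1)$ such that the following holds for all large $n$.
\begin{itemize}
\item[\rm(i)] If $h(x)\le n$, then $\PP(\text{not $n$-tame})\le C/n$, and $\PP(h(x_n)>R)\le C/R$ for all $R>0$.
\item[\rm(ii)] For every unit covector $\xi$, $\PP(\text{$n$-tame and }|f^n\xi|<e^{\chi n})\le e^{-\chi n}$.
\end{itemize}
\end{lemma}

\subsection{Cells and energies}\label{ss:cells}
Take a nonzero smooth radial function $\varphi\ge0$ on $\R^{d+2}$, supported in the ball of radius $1/2$. Let $\gamma$ be the restriction of $\varphi*\varphi$ to $\R^d$, normalized to have integral $1$. Its Fourier transform is a positive multiple of $\int_{|\xi|}^\infty\hat\varphi(t)^2t\,dt$, so it is nonnegative and nonincreasing in $|\xi|$. Viewing $\gamma$ as a function of the radius, put
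\[
\gamma_s(x,y)=e^{ds}\gamma(e^s\dist(x,y)),\qquad \cE_s(m)=\iint\gamma_s\,dm\,dm.
\]
For positive measures on $\R^d$, or on a fixed compact subset of $M$, cutting into small cubes and using Cauchy--Schwarz gives
\begin{equation}\label{eq:mono}
C^{-1}\cE_s(m)\le e^{ds}(m\times m)\{\dist\le2e^{-s}\}\le C\cE_{s'}(m)\qquad(0\le s\le s').
\end{equation}

Fix an invariant probability measure $\nu$ and a large constant $C_2$. Put $C_3=3C_2$ and $\tau=\chi/(2C_3)$. For large $n$ let $\ell=e^{-C_2n}$, and let $p_1,p_2,\dots$ be a maximal $\ell$-separated subset of $\{h\le n\}$. For $\theta\in[2,3]$ define the \emph{cells} and their boundary layer by
\begin{gather*}
Q_\alpha=B(p_\alpha,\theta\ell)\setminus\bigcup_{\alpha'<\alpha}B(p_{\alpha'},\theta\ell),\\
\partial=\{x:|\dist(x,p_\alpha)-\theta\ell|\le\ell^2\text{ for some }\alpha\}.
\end{gather*}
Only $O(1)$ centers lie within $4\ell$ of any point. Averaging over $\theta$, we can therefore fix $\theta$ with $\nu(\partial)=O(\ell)$.

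Call $Q_\alpha\setminus\partial$ the \emph{core} of $Q_\alpha$. Its $\ell^2$-neighborhood lies in $Q_\alpha$. If $(\omega,p_\alpha)$ is $n$-tame, then by (D) the $\ell^3$-neighborhood of the image of the core lies in $f^nQ_\alpha$.

\begin{lemma}[Energy of one cell]\label{lem:cell}
Let $m$ be a finite positive measure on a cell $Q$ with center $p$, and let $\cG$ be an event on which $(\omega,p)$ is $n$-tame. For $s\ge C_3n$,
\[
\EE\bigl[1_{\cG}\,Jf^n(p)\,\cE_{s+\chi n}(f^n_*m)\bigr]\le\PP(\cG)\,\cE_s(m)+Ce^{-\chi n}\cE_{s+C_3n}(m).
\]
\end{lemma}

\begin{proof}
Work in the charts $e_p$ and $e_{f^np}$. First replace the metrics by flat ones and $f^n$ by $B=D_pf^n$. By Plancherel's theorem,
\[
|\det B|\,\cE_t(B_*m)=(2\pi)^{-d}\int_{T_p^*M}\hat\gamma(e^{-t}f^n\xi)\,|\hat m(\xi)|^2\,d\xi.
\]
Take $t=s+\chi n$ and fix $\xi$. On $\cG$ the multiplier is always at most $\hat\gamma(e^{-s-C_3n}\xi)$. By Lemma~\ref{lem:tame}(ii), it is at most $\hat\gamma(e^{-s}\xi)$ outside an event of probability $e^{-\chi n}$. This proves the inequality for the linear model.

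The true distances on $Q$ and $f^nQ$ differ from those of the model by a factor $1+O(\ell e^{C'n})$. Since $\gamma$ is Lipschitz, \eqref{eq:mono} shows that each of the three terms changes by at most $\ell e^{C''n}$ times the flat energy $\cE_{s+C_3n}(m)$. The constants $C'$ and $C''$ do not depend on $C_2$, so this error is absorbed when $C_2$ is large.
\end{proof}

We will iterate the lemma along the scales
\begin{equation}\label{eq:scales}
n_j=\lfloor s_j/C_3\rfloor,\qquad s_{j+1}=s_j+\chi n_j\ge(1+\tau)s_j,
\end{equation}
starting from an arbitrary large $s_0$.

\subsection{Step 1 (some Sobolev regularity)}
Let $\nu=u^2\vol$ be an invariant probability measure, with $u\ge0$. Then $u$ is fixed by the unitary operators
\[
U_fv=(v\circ f^{-1})\,(J(f^{-1}))^{1/2}
\]
on $L^2(\vol)$. Put
\[
\pi_s=\gamma_s(x,y)|u(x)-u(y)|^2\,dx\,dy,\qquad \Pi(s,R)=\pi_s\{\min(h(x),h(y))\le R\}.
\]

Let $s\ge C_3n$. Near the cells and their tame images, $\int\gamma_s(x,y)\,dy=1+O(e^{-n})$. So there the pairs with both points in a set $B$ have $\pi_s$-mass $O(\nu(B))$. Also $\cE_s(u1_Q)=O(\nu(Q))$ for each cell $Q$, and
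\[
\tfrac12\pi_s(Q\times Q)=\nu(Q)-\cE_s(u1_Q)+O\bigl(e^{-n}\nu(Q)+\nu(Q\cap\partial)\bigr).
\]
If the center $p$ is tame, the same identity holds for $f^nQ$ at scale $s+\chi n$, with the same error. By invariance of $u$,
\[
\cE_{s+\chi n}(u1_{f^nQ})=(1+O(e^{-n}))\,Jf^n(p)\,\cE_{s+\chi n}\bigl(f^n_*(u1_Q\vol)\bigr).
\]

Choose events $\cG_\alpha$ of probability at least $1-\eta$ on which $p_\alpha$ is tame. A pair counted by $\Pi(s,n)$ either lies in one cell or has both points in $\partial$. Summing Lemma~\ref{lem:cell} over the cells therefore gives
\begin{equation}\label{eq:push}
\EE\sum_\alpha1_{\cG_\alpha}\,\pi_{s+\chi n}(f^nQ_\alpha\times f^nQ_\alpha)\ge(1-\eta)\Pi(s,n)-Ce^{-\chi n}.
\end{equation}

We use this twice. First let $\cG_\alpha$ be the event that $p_\alpha$ is tame, so $\eta=C/n$. The left side is at most $\Pi(s+\chi n,n)+C\nu\{h>n\}$. Hence
\[
\Pi(s_j,n_j)\le\Pi(s_{j+1},n_{j+1})+C/n_j.
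\]
Moreover $\Pi(s_j,n_j)\le\Pi(s_j,R)+C/R$, and $\Pi(s,R)\to0$ for fixed $R$ by continuity of translations in $L^2$. Thus $\Pi(s_j,n_j)\to0$, and summing over $j$ gives $\Pi(s_0,n_0)\le C/s_0$. In particular $\Pi(s,R)=O(1/s)$ for each $R$.

Next fix a large $R$, and add to $\cG_\alpha$ the condition $h(f^np_\alpha)\le R/2$. For large $n$ we can take $\eta=C/R$, and $f^nQ_\alpha\subset\{h\le R\}$. So \eqref{eq:push} gives
\[
\Pi(s_0,R)\le(1-\eta)^{-j}\Pi(s_j,R)+C\sum_{i<j}(1-\eta)^{-i-1}e^{-\chi n_i}.
\]
For large $R$ we have $(1-\eta)(1+\tau)>1$, so the first term tends to $0$. Therefore $\Pi(s,R)=O(e^{-2\tau s})$, and $u\in H^\sigma_{\rm loc}(M)$ for every $\sigma<\tau$.

\subsection{Step 2 (smoothness)}\label{ss:smooth}
By Lemma~\ref{lem:tame}, for all large $R$ and every $K$ there is $N$ such that
\begin{equation}\label{eq:half}
\PP\bigl(h(x_N)\le R/2,\ |f^N\xi|\ge K|\xi|\bigr)\ge\tfrac12\qquad(h(x)\le R,\ \xi\in T_x^*M).
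\end{equation}
Suppose $u\in H^\sigma_{\rm loc}$ with $\sigma>0$. Choose $K$ with $(K/\sqrt2)^{2\sigma}\ge4$. Let $\psi\colon M\to[0,1]$ be smooth, supported in $\{h<R\}$ and equal to $1$ on $\{h\le R/2\}$. Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For $0\le\ve\le1$, quantize
\[
b_\ve(x,\xi)=\psi(x)\langle\xi\rangle^{\sigma+1/2}\langle\ve\xi\rangle^{-1/2}
\]
to a pseudodifferential operator $B_\ve$ with kernel supported in a fixed compact set. Since $\langle\xi\rangle/\langle\ve\xi\rangle$ increases with $|\xi|$, \eqref{eq:half} gives $\EE\,b_\ve^2(f^N\xi)\ge2b_\ve^2(\xi)$ for $|\xi|\ge1$. So the operators
\[
G_\ve=\EE\bigl[U_{f^N}^{-1}B_\ve^*B_\ve U_{f^N}\bigr]-2B_\ve^*B_\ve
\]
form a bounded family of order $2\sigma+1$ with nonnegative principal symbols, and their kernels are supported in a fixed compact set. For $\ve>0$ each has order $2\sigma$ and can be paired with $u$.

The sharp G\aa rding inequality \cite[\S18.1]{Hor} gives $\langle G_\ve u,u\rangle\ge-C$, where $C$ depends on a local $H^\sigma$ norm of $u$ but not on $\ve$. By invariance, the left side equals $-\|B_\ve u\|^2$. Letting $\ve\to0$ gives $B_0u\in L^2$. As $R$ is arbitrarily large, $u\in H^{\sigma+1/2}_{\rm loc}$. By induction, $u$ is smooth.

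\subsection{Step 3 (positivity and ergodicity)}
On $\{u>0\}$ put $\xi_x=d_x\log u^2$. Invariance gives $\xi_{fx}=f(\xi_x-d_x\log Jf)$. Use \eqref{eq:half} with $K=4$, and let $t_0>0$ exceed twice the maximum of $|d\log Jf^N|$ on $\{h\le R\}$ over all words. The sets $B_t=\{h\le R,\ |\xi_x|>t\}$ then satisfy
\[
\nu(B_{2t})=\EE\,\nu\bigl((f^N)^{-1}B_{2t}\bigr)\ge\tfrac12\nu(B_t)\qquad(t\ge t_0).
\]
On the other hand $t^2\nu(B_t)\le4\int_{\{h\le R\}}|du|^2$. Hence $\nu(B_{t_0})=0$, and $|d(u^2)|\le t_0u^2$ on $\{h<R\}$. By Gronwall's inequality the zero set of $u$ is open. It is also closed, hence empty. This proves (i).

Applying (i) to the normalized restriction of $\nu$ to an invariant set of positive measure shows that $\nu$ is ergodic. The average of two absolutely continuous invariant probability measures is then ergodic, so they coincide. For a conservative walk $u$ is an invariant function, hence constant. This proves Proposition~\ref{prop:reg}. \qed

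\section{Local dimensions of stationary measures}\label{sec:dim}

In this section and in Appendix~\ref{app:inv}, logarithms are to base $2$. Let $\nu$ be an ergodic stationary probability measure, and let $z=(\omega,x)$ be distributed according to the natural extension. Thus $\omega$ is two-sided, $x$ has law $\nu$, and the future $(\omega_i)_{i\ge0}$ is independent of $x$ and the past. The skew product $T$ is invertible and ergodic.

Let $\lambda_1>\dots>\lambda_k$ be the Lyapunov exponents, with Oseledets spaces $E_i(z)$ of dimensions $d_i$. The space $E=\bigoplus_{\lambda_i\ge0}E_i$ depends only on $x$ and the past. The stable space $F=\bigoplus_{\lambda_j<0}E_j$ depends only on $x$ and the future.

\begin{theorem}[Dichotomy]\label{thm:dich}
Assume {\rm(G)}, and suppose that $F$ spans. There are a sequence of random scales $L\to\infty$ independent of $x$, random variables $\kappa_i\in[0,d_i]$, and a number $\fh\in[0,\infty)$ that vanishes exactly when $\nu$ is invariant, such that:
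\begin{itemize}
\item[\rm(i)] $-L^{-1}\log\nu(B(x,2^{-L}))$ converges in law to $d-\sum\kappa_i$;
\item[\rm(ii)] almost surely, $\sum\lambda_i\kappa_i=\sum\lambda_id_i+\fh$;
\item[\rm(iii)] almost surely, either $\sum_{\lambda_j<0}\kappa_j\ge1$, or $\kappa_i=0$ whenever $\lambda_i\ge0$.
\end{itemize}
If $\nu$ is invariant and the unstable spaces also span, then {\rm(iii)} also holds with the signs of the exponents reversed.
\end{theorem}

Below, ``w.h.p.'' means with probability tending to $1$ as $L\to\infty$. Unless a norm is shown, $O(1)$ and $o(L)$ are meant in probability. When a time $n$ occurs, the bounds on probabilities are uniform in $n$.

For a vector $v$, let $[v]_t$ be the dyadic cube of side $2^{-\lfloor t\rfloor}$ containing it. For a discrete random variable $U$, let $\iota(U)$ be minus the logarithm of the probability of the value it takes. Its entropy is $\sH(U)=\EE\,\iota(U)$, and $\sI$ denotes mutual information. Direct summation gives three inequalities, which we combine with Markov's inequality.
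\begin{itemize}
\item[(I1)] If each value of $U$ allows at most $N$ values of $V$, then $\EE\,2^{\iota(V)-\iota(U)}\le N$.
\item[(I2)] $\EE\,2^{\iota(U,V,W)+\iota(W)-\iota(U,W)-\iota(V,W)}\le1$.
\item[(I3)] Let $X$ have law $\rho\ll\theta$, where $\theta$ is a probability measure, and let $B$ be the atom of $X$ in a countable partition. Then $\EE\bigl[\frac{\rho(B)}{\theta(B)}\big/\frac{d\rho}{d\theta}(X)\bigr]\le1$. If the partition is a grid of boxes in $\R^d$ and $KB$ is the concentric dilate, then $\EE[\theta(KB)/\rho(B)]\le(K+2)^d$.
\end{itemize}

\subsection{Step 1 (a Euclidean model)}
Choose measurable isomorphisms $I_z\colon T_xM\to\prod\R^{d_i}$ that map each $E_i(z)$ isometrically onto $\R^{d_i}$. Put
\[
\bar e_z=e_x\circ I_z^{-1},\qquad R_z(a)=\bar e_z\{v:|v_i|\le2^{-a_i}\text{ for all }i\}\quad(a\in\R^k).
\]
The matrix $A_n(z)=I_{T^nz}D_xf^nI_z^{-1}$ is block diagonal, with blocks $A_n^i$. Since $\log\Theta$ has all moments, the Oseledets theorem gives
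\begin{equation}\label{eq:osel}
\log\bigl\|(2^{-\lambda_in}A_n^i)^{\pm1}\bigr\|=o(|n|)\quad\text{almost surely and in }L^2.
\end{equation}
Put $n_0=\lfloor L/(3C_0)\rfloor$ for a large constant $C_0>\max|\lambda_i|$. By (D) and the ergodic theorem, w.h.p.\ all the maps $e_{x_n}^{-1}f^ne_x$ with $|n|\le n_0$ have $C^2$ norm at most $2^{L/3}$ on the ball of radius $2^{-L/3}$.

Partition $M$, up to a $\nu$-null set, into countably many open sets, each relatively compact in a coordinate chart. Refine each by a grid of mesh $2^{-L}$, translated at random independently of $z$. Let $Q$ be the atom of $x$. Its diameter is $O(2^{-L})$, and w.h.p.\ it contains $B(x,2^{-L}/L)$. Upper local dimensions are at most $d$ almost everywhere, so $-\log\nu(Q)\le(d+1)L$ w.h.p.

Let $\nu^n=(\omega_{-1}\circ\dots\circ\omega_{-n})_*\nu$. This is the law of $x$ given $(\omega_i)_{i\ge-n}$. Put
\[
g(z)=\frac{d\nu^1}{d\nu}(x)\in(0,\infty],\qquad\fh=\EE\log g\in[0,\infty].
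\]
The number $\fh$ is the Furstenberg entropy, and it vanishes exactly when $\nu$ is invariant.

\begin{lemma}[Information in the past]\label{lem:furst}
We have $\fh<\infty$. For $0\le n\le n_0$, both $\log\frac{d\nu^n}{d\nu}(x)$ and $\log\frac{\nu^n(Q)}{\nu(Q)}$ equal $n\fh+o(L)$.
\end{lemma}

\begin{proof}
For $i<n_0$ put
\[
g_i=\frac{\nu^{i+1}(Q)}{\nu^i(Q)}=\frac{(\omega_{-i-1})_*\nu\,(f^{-i}Q)}{\nu(f^{-i}Q)}.
\]
The set $f^{-i}Q$ is the atom of $x_{-i}$ in a partition independent of $(\omega_{-i-1},x_{-i})$. Its diameter tends to $0$ in probability, uniformly in $i$. Approximate the density of $f_*\nu$ with respect to $f_*\nu+\nu$ in $L^1$ by uniformly continuous functions. It follows that the distance in $[0,\infty]$ between $g_i$ and $g(T^{-i}z)$ tends to $0$ in probability, uniformly in $i$. Also $\EE g_i^{-1}\le1$. So for every $K$, truncation and the ergodic theorem give
\[
\log\frac{\nu^n(Q)}{\nu(Q)}=\sum_{i<n}\log g_i\ge n\,\EE\min(\log g,K)-o(L).
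\]
The left side is at most $(d+1)L$ w.h.p., so taking $n=n_0$ gives $\fh<\infty$. Thus $\nu^n\ll\nu$, and
\[
\log\frac{d\nu^n}{d\nu}(x)=\sum_{i<n}\log g(T^{-i}z)=n\fh+o(L).
\]
The matching upper bound for $\nu^n(Q)/\nu(Q)$ follows from (I3).
\end{proof}

Let $z'=(\omega',x')$ be a conditionally independent copy of $z$ given the partition, $Q$ and $(\omega_i)_{i\ge-n_0}$. Given $z'$ and the partition, $x$ has law $\nu^{n_0}_Q$, the normalized restriction of $\nu^{n_0}$ to $Q$. Put
\[
X=(X_1,\dots,X_k)=\bar e_{z'}^{-1}(x)
\]
if $Q$ lies in the image of the unit ball under $\bar e_{z'}$, as it does w.h.p. Otherwise put $X=0$. \emph{All informations and entropies of functions of $X$ refer to its conditional law given $L$, $z'$ and the partition.}

\begin{lemma}[Boxes and cubes]\label{lem:model}
There is $\beta\in(0,1/2)$ such that, for $a\in(1,1+\beta)^k$ and $0\le n\le n_0$,
\[
-\log\nu^n(R_z(La))=-\log\nu(Q)-n\fh+\iota\bigl([X_1]_{La_1},\dots,[X_k]_{La_k}\bigr)+o(L).
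\]
\end{lemma}

\begin{proof}
We first use Brin's argument for H\"older continuity of Oseledets spaces. In the charts along the orbit of $z'$, the derivatives of $f^{\pm n_0}$ at $x$ and $x'$ differ by at most $2^{-L/2}$ w.h.p. So a unit vector of $E_i(z)$, viewed in the chart as a vector at $x'$, has images of length $2^{\pm\lambda_in_0+o(L)}$. Its component along $E_j(z')$ is therefore at most $2^{-|\lambda_i-\lambda_j|n_0+o(L)}$.

For small $\beta$, the off-diagonal blocks of $D_0(\bar e_{z'}^{-1}\bar e_z)$ are thus $O(2^{-\beta L})$. This transition map and its inverse have $C^2$ norm $O(1)$ near $0$. Hence $\bar e_{z'}^{-1}R_z(La)$ lies between two boxes centered at $X$ whose sides are within a factor $O(1)$ of $2^{-La_i}$. Also $R_z(La)\subset Q$ w.h.p.

By Lemma~\ref{lem:furst}, the density of $\nu^{n_0}_Q$ with respect to $\nu^n_Q$ is $2^{o(L)}$ at $x$. Apply (I3) to these two measures. Its second part bounds the $\nu^n_Q$-measure of the outer box from above. Its first part, together with (I1), bounds that of the inner box from below. Both bounds have the form $2^{-\iota+o(L)}$, with $\iota$ as in the statement. Finally, $\log\nu^n(Q)=\log\nu(Q)+n\fh+o(L)$.
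\end{proof}

\subsection{Step 2 (the scaling limit)}\label{ss:limit}
Write $\lambda=(\lambda_1,\dots,\lambda_k)$ and $\one=(1,\dots,1)$, and consider the convex cone
\[
\cC=\{a\in(0,\infty)^k:\max a_i<(1+\beta)\min a_i\}.
\]
Decrease $\beta$ so that $\lambda_ia_j>\lambda_ja_i$ on $\cC$ whenever $i<j$. After $L$ is multiplied by a constant, Lemma~\ref{lem:model} applies near any point of $\cC$.

Now let $L$ be independent of $z$, with $\log L$ uniform in $[N,2N]$. The variables $-L^{-1}\log\nu(R_z(La))$ are tight. Let $N\to\infty$ along a subsequence for which they converge jointly in law at all rational $a\in\cC$. All later limits are taken along this subsequence.

The limit $\Phi$ is monotone. By Lemma~\ref{lem:model} and (I1), it is $d_i$-Lipschitz in $a_i$. So it extends to a random function on $\cC$, and convergence in law holds at all points. It has three properties.
\begin{itemize}
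\item[(P1)] $0\le\Phi(a)\le d\max a_i$, and $\partial_i\partial_j\Phi\le0$ as a distribution for $i\ne j$.
\item[(P2)] For $r>0$, the function $\Phi(r\,\cdot)/r$ has the same law as $\Phi$.
\item[(P3)] On a compact subset of $\cC$, the function $\Phi(\cdot+s\lambda)+s\fh$ has the same law as $\Phi$ for all small $s\ge0$.
\end{itemize}
For (P1), Lemma~\ref{lem:model} and (I2) give $\Phi(a\vee a')+\Phi(a\wedge a')\le\Phi(a)+\Phi(a')$ for nearby $a,a'$. Property (P2) follows from the choice of $L$. For (P3), let $n=\lfloor sL\rfloor$. By \eqref{eq:osel} and (D), for each $\ve>0$ the preimage of $R_{T^nz}(La)$ under $f^n$ lies w.h.p.\ between the boxes $R_z(L(a+s\lambda\pm\ve\one))$. By Lemma~\ref{lem:model} at $T^nz$, the $\nu$-measure of this preimage is $2^{n\fh+o(L)}\nu(R_{T^nz}(La))$. Since $T^nz$ has the law of $z$, (P3) follows.

\begin{lemma}[Product structure]\label{lem:prod}
Almost surely $\Phi(a)=\sum\Phi_i(a_i)$, where $\Phi_i(0+)=0$ and $0\le\Phi_i'\le d_i$. The function $\Phi_i$ is linear if $\lambda_i\ne0$, and $\sum\lambda_i\Phi_i(1)=-\fh$.
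\end{lemma}

\begin{proof}
Let $\bar\Phi=\EE\Phi$. By (P2) and (P3), $\sum_ja_j\partial_j\bar\Phi=\bar\Phi$ and $\sum_j\lambda_j\partial_j\bar\Phi=-\fh$. Differentiate both identities in $a_i$ and eliminate $\partial_i^2\bar\Phi$ to get
\[
\sum_{j\ne i}(\lambda_ia_j-\lambda_ja_i)\,\partial_i\partial_j\bar\Phi=0.
\]
The mixed derivatives are nonpositive measures, and the coefficients are positive for $j>i$. Taking $i=1,2,\dots$ in turn shows that all mixed derivatives of $\bar\Phi$ vanish. By (P1), so do those of $\Phi$ almost surely. This gives the decomposition.

Let $\lambda_i\ne0$ and $0<r<\beta t$. By (P3), the law of the slope $(\Phi_i(t+r)-\Phi_i(t))/r$ does not depend on $t$. By (P2), it does not depend on $r$ either. The slope on a short interval is the average of the slopes on its two halves, and all three have the same second moment. So they agree almost surely, and $\Phi_i$ is linear.

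Finally, by (P3) the second moment of $\Phi(\one)+s(\sum\lambda_i\Phi_i(1)+\fh)$ is constant for small $s\ge0$. This gives the last assertion.
\end{proof}

Put $\kappa_i=d_i-\Phi_i(1)$. Parts (i) and (ii) of Theorem~\ref{thm:dich} follow.

Since $|X|=O(2^{-L})$, Lemma~\ref{lem:model} and (I1) give, jointly in law for $1<t<1+\beta$,
\begin{equation}\label{eq:marg}
\frac{\iota([X_i]_{tL})}{L}\to\Phi_i(t)-\Phi_i(1),\qquad\frac{\iota([X]_{tL})}{L}\to\sum_i(\Phi_i(t)-\Phi_i(1)).
\end{equation}
These variables are bounded in every $L^p$ because $|X|\le1$. Hence the total correlation
\[
\sT(X,t)=\sum_i\sH([X_i]_t)-\sH([X]_t)
\]
satisfies $\sT(X,(1+\beta/2)L)=o(L)$.

\subsection{Step 3 (changing the future)}
Let $\mathcal R=(0,\beta/(8C_0))\times(1+\beta/8,1+\beta/4)$ and $t_1=(1+\beta/4)L$. For $0\le n\le\beta L/(8C_0)$ put $X^n=A_n(z')X$. Write $X^n=(Y,Z)$, where $Y$ collects the coordinates with $\lambda_i\ge0$ and $Z$ the others. We use $E$ and $F$ also for these two coordinate subspaces.

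W.h.p.\ $\|A_n(z')\|\le2^{\beta L/4}$, so $[X_i]_{(1+\beta/2)L}$ determines $[X_i^n]_{t_1}$ up to boundedly many choices. Therefore
\begin{equation}\label{eq:tc}
\sT(X^n,t_1)=o(L).
\end{equation}

Form $z''$ from $z'$ by replacing the letters from time $n$ onward with independent ones. This changes neither the law of $z'$ nor the conditional law of $x$, so \eqref{eq:tc} holds for $z''$ too. At time $n$ the two trajectories have the same space $E$, and the new stable space is the graph of a linear map $\Lambda\colon F\to E$. In the new coordinates the vector $X^n$ becomes $(B(Y-\Lambda Z),B'Z)$, with $B$ and $B'$ invertible. The law of $(\Lambda,B,B')$ does not depend on $n$ or $L$. Hence
\begin{equation}\label{eq:shear}
\sI\bigl([Y-\Lambda Z]_{t_1};[Z]_{t_1}\bigr)=o(L).
\end{equation}

Repeat this independently to obtain $\Lambda_1,\Lambda_2,\dots$. Since the stable spaces span, the images of these maps almost surely span $E$. Given $\ve>0$, we can thus fix $p$ and $K$ such that $K^{-1}\le\sum_{l\le p}\Lambda_l\Lambda_l^*\le K$ with probability at least $1-\ve$.

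For a random vector $V$ in $\R^r$, define its \emph{deficiency} on a window of $m$ scales by
\[
\kappa(V;t,m)=r-\frac{\iota([V]_{t+m})-\iota([V]_t)}m.
\]
It is at most $r$, and by (I1) its negative part has $L^2$ norm $O(1/m)$.

Apply Lemma~\ref{lem:inv} of Appendix~\ref{app:inv} to \eqref{eq:tc} and \eqref{eq:shear}. For large $m$ and all sufficiently large $m'$, it gives an integer $q$ with the following property. If $L$ is far along our sequence and $t/L$ is uniform in $(1+\beta/8,1+\beta/4)$, then with probability $1-O(\ve)$,
\begin{equation}\label{eq:local}
\sum_{\lambda_i\ge0}\kappa(X_i^n;t,m')\le\ve\qquad\text{or}\qquad\sum_{\lambda_j<0}\kappa(X_j^n;t+q,m)\ge1-\ve.
\end{equation}

\subsection{Step 4 (decorrelating the scales)}\label{ss:divcurl}
The alternative \eqref{eq:local} holds on windows of bounded length, and different windows might choose different cases. However, the deficiency along $E_i$ moves through the $(n,t)$-plane with speed $\lambda_i$. We show that deficiencies with different speeds are uncorrelated, so the alternative passes to their averages.

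For $y=(n,t)\in\R^2$ put
\[
u_i(y)=d_i(t+\lambda_in-L)-\iota\bigl([X_i^{\lfloor n\rfloor}]_t\bigr),\qquad\mathbf e_i=(1,-\lambda_i).
\]
By (I1), \eqref{eq:osel} and stationarity, uniformly in $y$ and $L$,
\begin{equation}\label{eq:wave}
\begin{gathered}
\|u_i(y+y')-u_i(y)\|_2\le C(1+|y'|),\\
\|u_i(y+r\mathbf e_i)-u_i(y)\|_2=o(|r|)\quad\text{as }|r|\to\infty.
\end{gathered}
\end{equation}
With \eqref{eq:marg}, this gives for $(s,t)\in\mathcal R$, jointly in law,
\begin{equation}\label{eq:ulim}
L^{-1}u_i(sL,tL)\to\int_1^{t+\lambda_is}(d_i-\Phi_i').
\end{equation}
These variables are uniformly bounded in $L^4$.

For $\lambda_j<0$, let $\hat\kappa_j$ be $u_j(0,(1+\beta/2)L)/(\beta L/2)$ truncated to $[0,d_j]$. Since $\Phi_j$ is linear, $\hat\kappa_j\to\kappa_j$ jointly with \eqref{eq:ulim}. So the function
\[
v_j(n,t)=u_j(n,t)-\hat\kappa_j(t+\lambda_jn-L)
\]
satisfies \eqref{eq:wave}, and $L^{-1}v_j(sL,tL)\to0$ in $L^2$ for $(s,t)\in\mathcal R$.

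Put $\Gamma=(1-\sum_{\lambda_j<0}\hat\kappa_j)_+$. Fix a smooth $w\ge0$ with compact support in $\mathcal R$, and define
\begin{gather*}
\langle\phi\rangle=\EE\Bigl[L^{-2}\int w(y/L)\phi(y)\,dy\Bigr],\\
D\phi(n,t)=\frac{\phi(n,t+m')-\phi(n,t)}{m'},\qquad D'\phi(n,t)=\frac{\phi(n,t+q+m)-\phi(n,t+q)}m.
\end{gather*}
The deficiencies in \eqref{eq:local} are $Du_i$ and $D'u_j=\hat\kappa_j+D'v_j$. They are bounded above and have small negative parts. So for $m'\ge m$, \eqref{eq:local} gives
\begin{equation}\label{eq:ineq}
\liminf\Bigl\langle\Gamma\sum_{\lambda_i\ge0}Du_i\Bigl(\sum_{\lambda_j<0}D'u_j-1\Bigr)\Bigr\rangle\ge-C(\ve+1/m).
\end{equation}

We claim that for $\lambda_i\ge0>\lambda_j$,
\begin{equation}\label{eq:dc}
\limsup\,\bigl|\langle\Gamma\,Du_i\,D'v_j\rangle\bigr|\longrightarrow0\quad\text{as }m'\to\infty,\text{ uniformly in }q.
\end{equation}
Put $r=m'/(\lambda_i-\lambda_j)$, so that $(0,m')=r\mathbf e_j-r\mathbf e_i$. Let $D''\phi=(\phi(\cdot+r\mathbf e_j)-\phi)/m'$. By \eqref{eq:wave}, $\|Du_i-D''u_i\|_2\to0$ as $m'\to\infty$, while $\|D'v_j\|_2\le C$. So we may replace $D$ by $D''$.

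Denote formal adjoints by a star. Moving $D'$ onto $u_i$ and then $D''$ onto $v_j$ gives
\[
\langle\Gamma\,D''u_i\,D'v_j\rangle-\langle\Gamma\,D'^*u_i\,D''^*v_j\rangle\to0\qquad(L\to\infty).
\]
Indeed, $\Gamma$ does not depend on $y$. Each term in which a difference falls on $w(y/L)$ is bounded by a multiple of $|v_j|/L$ times a difference of $u_i$, so it tends to $0$. Finally, \eqref{eq:wave} gives $\|D'^*u_i\|_2\le C$, and $\|D''^*v_j\|_2\to0$ as $m'\to\infty$. This proves \eqref{eq:dc}.

Since $\Gamma(\sum\hat\kappa_j-1)=-\Gamma^2$, \eqref{eq:ineq} and \eqref{eq:dc} show that $\limsup\langle\Gamma^2\sum_{\lambda_i\ge0}Du_i\rangle$ can be made smaller than any positive number. Moving $D$ onto $w$ and using \eqref{eq:ulim}, we see that this limit equals
\[
\EE\Bigl[\Bigl(1-\sum_{\lambda_j<0}\kappa_j\Bigr)_+^2\sum_{\lambda_i\ge0}\iint w(s,t)\bigl(d_i-\Phi_i'(t+\lambda_is)\bigr)\,ds\,dt\Bigr].
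\]
This is nonnegative and independent of $\ve$, $m$ and $m'$, so it vanishes.

On the event $\sum_{\lambda_j<0}\kappa_j<1$, we thus have $\Phi_i'=d_i$ on a fixed interval whenever $\lambda_i\ge0$. The event is unchanged by dilation. So (P2) gives $\Phi_i'=d_i$ on $(0,\infty)$, and $\kappa_i=0$. This proves (iii).

From (G) we used only the chart bounds and $\int h\,d\nu<\infty$. If $\nu$ is invariant, the argument therefore applies to the inverse walk, which has the same boxes and the same $\Phi$. This proves the last assertion of Theorem~\ref{thm:dich}. \qed

\section{From full dimension to absolute continuity}\label{sec:full}

\begin{proposition}[Full dimension]\label{prop:full}
Assume {\rm(G)} and {\rm(E)}, and suppose that the walk is conservative or that $M$ is compact. Let $\nu$ be an ergodic invariant probability measure with $\sum\lambda_id_i=0$. Suppose that for every $\ve>0$ there are arbitrarily large $S$ for which
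\[
G_S=\{x:\nu(B(x,e^{-S}))\le e^{-(d-\ve)S}\}
\]
has measure at least $3/4$. Then $\nu$ is absolutely continuous.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Remark~\ref{rmk:span}, Theorem~\ref{thm:dich} applies. Its part (i) gives $\sum\kappa_i\le d-\dim\nu$ almost surely. We show that all $\kappa_i$ vanish. In case (b) this is immediate.

In case (a) we have $\sum\lambda_id_i\ge0$, so (ii) gives $\sum\lambda_i\kappa_i\ge0$. There is a negative exponent because $F$ spans, and hence $\lambda_1>0$. In the first alternative of (iii) we would get $\lambda_1\sum_{\lambda_i>0}\kappa_i\ge\lambda_-$. Then $\sum\kappa_i\ge1+\lambda_-/\lambda_1$, which is excluded. In the second alternative, $\sum\lambda_i\kappa_i\ge0$ forces all $\kappa_i$ to vanish. Now (ii) gives $\fh=0$, so $\nu$ is invariant.

In case (c), one of the sums $\sum_{\lambda_j<0}\kappa_j$ and $\sum_{\lambda_i>0}\kappa_i$ is less than $1$. By (iii) or its reversed form, every $\kappa_i$ outside this sum vanishes. The other form of (iii) then shows that the remaining ones vanish.

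In all cases $\nu$ is invariant, and (ii) gives $\sum\lambda_id_i=0$. By (i), Proposition~\ref{prop:full} applies. Proposition~\ref{prop:reg} completes the proof.
\end{proof}

We prove Proposition~\ref{prop:full} first for conservative walks. Write $|m|$ for the mass of a measure $m$.

\subsection{Step 1 (discarding trajectories)}
Given $m\le\nu$ and a large $n$, restrict $m$ to the cores of those cells of \S\ref{ss:cells} whose centers are $n$-tame. Let $m'$ be the image of this restriction under $f^n$. It is a random measure with $m'\le\nu$. The images of distinct cores are at least $\ell^3$ apart, so Lemmas~\ref{lem:tame} and~\ref{lem:cell} give
\begin{equation}\label{eq:thin}
\begin{gathered}
\EE|m'|\ge|m|-C/n,\\
\EE\,\cE_{s+\chi n}(m')\le\cE_s(m)+Ce^{-\chi n}\cE_{s+C_3n}(m)\qquad(s\ge C_3n).
\end{gathered}
\end{equation}
When we repeat this operation we use fresh letters. Limits of measures $m\le\nu$ are taken in the weak-$*$ topology of $L^\infty(\nu)$, in which the mass and each $\cE_s$ are continuous.

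\subsection{Step 2 (slow growth of the energy)}
Put $\cI_S(m)=\int_0^Se^{-\tau s}\cE_s(m)\,ds$. Use \eqref{eq:thin} at scales above $(C_3+\chi)n$, and the trivial bound $\cE_s\le Ce^{ds}$ below. For a constant $C_4$ this gives
\[
\EE\,\cI_{S-C_3n}(m')\le e^{C_4n}+2e^{-\tau\chi n}\cI_S(m).
\]
Suppose $\EE\,\cI_S(m)\le e^B$, and take $n=\lfloor B/(2C_4)\rfloor$. There are $\tau'>0$ and $B_*$ such that, for $B\ge B_*$, we get $\EE\,\cI_{S-C_3n}(m')\le e^{(1-\tau')B}$.

Start with the restriction of $\nu$ to the intersection of $G_S$ with a fixed large compact set. Its mass is at least $1/2$, and by \eqref{eq:mono} we can take $B=2\ve S$. Iterate until $B<B_*$. The values of $B$ form a geometric sequence. So the expected loss of mass is $O(1/B_*)$, and the upper limit of integration decreases by $O(\ve S)$.

Fix $B_*$ large and $\ve$ small. For arbitrarily large $S$ we obtain a random $m\le\nu$ with $\EE|m|\ge1/4$ and $\EE\,\cI_{S/2}(m)\le e^{B_*}$. By Markov's inequality, some realization has $|m|\ge1/8$ and $\cI_{S/2}(m)\le10e^{B_*}$. Pass to a limit as $S\to\infty$, restrict it to a compact set, and use \eqref{eq:mono}. We get a nonzero measure $m_0\le\nu$ with
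\[
\cE_s(m_0)\le Ce^{\tau s}\qquad(s\ge0).
\]

\subsection{Step 3 (bounded energy)}
Take the scales \eqref{eq:scales}, and let $m_{j+1}=m_j'$ with $n=n_j$. For large $s_0$ we have $\EE|m_j|\ge|m_0|/2$ for all $j$. Induction using \eqref{eq:thin} gives
\[
\EE\,\cE_{s_j+t}(m_j)\le B_je^{\tau t}\quad(t\ge0),\qquad B_{j+1}=(1+Ce^{-\chi n_j/2})B_j.
\]
The numbers $B_j$ are bounded. Choose realizations with mass bounded below and $\cE_{s_j}(m_j)$ bounded above, and let $m\ne0$ be a limit point. By \eqref{eq:mono}, $\sup_s\cE_s(m|_K)<\infty$ for every compact $K$, so $m$ has a density in $L^2_{\rm loc}$. Thus $\nu$ has a nonzero absolutely continuous part. By ergodicity, $\nu$ is absolutely continuous.

\subsection{Step 4 (finding an invariant volume)}
Now let $M$ be compact and the walk arbitrary. We show that it preserves a smooth volume. After a conformal change of metric it is then conservative, and Steps 1--3 apply.

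All trajectories are tame. So for small $\sigma>0$ and large $N$, Lemma~\ref{lem:tame} gives $\EE|f^N\xi|^{-2\sigma}\le1/8$ for all unit covectors $\xi$. Let $\cU=\int U_f\,d\mu(f)$. As in \cite{DD}, G\aa rding's inequality gives
\[
\|\cU^Nv\|_{H^{-\sigma}}^2\le\EE\|U_{f^N}v\|_{H^{-\sigma}}^2\le\tfrac14\|v\|_{H^{-\sigma}}^2+C\|v\|_{H^{-\sigma-1/2}}^2.
\]
By Rellich's theorem, $\cU^N$ has essential norm at most $1/2$ on $H^{-\sigma}$. So $\cU^*$ has essential spectral radius less than $1$ on $H^\sigma$.

The logarithm of $\phi_n=(\cU^*)^n1=\EE(Jf^n)^{1/2}$ has Lipschitz constant at most $e^{C_5n}$. For $n=\lfloor S/C_5\rfloor$, the function $\phi_n$ is thus constant up to a bounded factor on balls of radius $e^{-S}$. Hence
\[
\int_{G_S}\phi_n\,d\nu\le Ce^{\ve S}\int\phi_n\,d\vol.
\]
Since $\sum\lambda_id_i=0$, the ergodic theorem shows that the left side is at least $e^{-o(n)}$. As $\ve$ is arbitrary, $\cU^*$ has spectral radius at least $1$ on $H^\sigma$.

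It therefore has an eigenvector $v\in L^2$ with eigenvalue $\zeta$, where $|\zeta|\ge1$. But $\cU^*$ is an average of unitary operators, so $U_f^{-1}v=\zeta v$ for $\mu$-a.e.\ $f$. Thus $|v|^2\vol$ is invariant, and by Proposition~\ref{prop:reg} it is a smooth volume. This proves Proposition~\ref{prop:full}. \qed

\section{Sharpness of the thresholds}\label{sec:ex}

We prove Proposition~\ref{prop:sharp}.

\subsection{A horseshoe in a hypersurface}
Let $d\ge3$, let $q$ be a large integer, and put
\[
a=2(2q)^{d-2},\qquad D=\operatorname{diag}\Bigl(a,\frac1{2q},\dots,\frac1{2q},\frac12\Bigr)\in SL_d(\R).
\]
Choose $q^{d-2}$ disjoint closed intervals $I_\alpha\subset[0,1]$ of length $1/a$, and as many disjoint closed cubes $C_\alpha\subset[0,1]^{d-2}$ of side $1/(2q)$. Affine maps with linear part $D$ send
\[
I_\alpha\times[0,1]^{d-2}\times[-1,1]\quad\text{onto}\quad[0,1]\times C_\alpha\times[-\tfrac12,\tfrac12].
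\]
They extend to a volume-preserving diffeomorphism $g$ of a large flat torus $M$. To see this, join them to the inclusions through volume-preserving affine maps with disjoint images, and extend the generating divergence-free fields by cutting off their potentials.

The map $g$ has a horseshoe $K$ in the hyperplane $\{x_d=0\}$. Its uniform Bernoulli measure $\nu$ is a product of two self-similar measures, and
\[
\dim\nu=(d-2)\log q\,\Bigl(\frac1{\log a}+\frac1{\log2q}\Bigr).
\]
This is less than $d-1$ and tends to $d-1$ as $q\to\infty$.

It remains to build a walk. Call $\int\log|f\xi|\,d\mu(f)$ the \emph{drift} of $\mu$ at a unit covector $\xi$.

\paragraph{Drift over the horseshoe.}
For $v$ in the unit ball of $\R^{d-1}$, let $\sigma_v$ be a smooth family of volume-preserving diffeomorphisms equal to $(x',x_d)\mapsto(x'+x_dv,x_d)$ near $K$. They fix $K$ pointwise. For a unit covector $\xi=(\xi',\xi_d)$ over $K$, the last coordinate of $g^N\sigma_v\xi$ is $2^N(\xi_d-\xi'(v))$. So for uniform $v$, the law $\mu_1$ of $g^N\sigma_v$ has drift at least $N\log2-C$ over $K$.

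\paragraph{Drift elsewhere.}
Take a small ball $B(p,r)$ disjoint from $K$, a skew-symmetric matrix $S$, and a smooth radial function $\psi$ compactly supported in the ball. The twist
\[
\rho_t(x)=p+\exp(t\psi(x)S)(x-p)
\]
preserves volume and fixes $K$. It satisfies $|\rho_t\xi|=|\xi-t\zeta|$, where $\zeta=\xi(S(x-p))\,d_x\psi$. For $t$ uniform in $[0,T]$, the drift is at least $\log\max(1,T|\zeta|)-C'$, with $C'$ depending only on $d$. Every unit covector over $M\setminus K$ has $\zeta\ne0$ for some twist.

Choose $N$ so that $\mu_1$ has drift greater than $C'+1$ over an open neighborhood $U$ of $K$. By compactness, an average $\mu_2$ of finitely many such laws of twists has drift at least $-C'$ everywhere, and arbitrarily large drift over $M\setminus U$ when $T$ is large. Then $\frac12(\mu_1+\mu_2)$ has uniformly positive drift. So does a close finitely supported approximation by the same maps. This approximation satisfies (E) by the law of large numbers for martingales. Its generators act on $K$ as $g^N$ or as the identity, so $\nu$ is invariant and ergodic. This proves (1).

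\subsection{Products}
By Furstenberg's theorem on random matrix products, a finitely supported symmetric generating measure on $SL_r(\mathbb Z)$, $r\ge2$, satisfies (E) on $\T^r$. Also, (E) passes to products of independent walks.

For (2), take such a product on $\T^2\times\T^{d-2}$, with $\nu=\delta_0\otimes\vol$.

For (3), take the product of such a walk on $\T^{d-1}$ with the walk on $\R\cup\{\infty\}$ generated by $y\mapsto2y$ and $y\mapsto2y+1$. From every point, with positive probability, the derivative of the second walk in the round metric is $O(2^{-n})$. So (E) holds, and we take $\nu=\vol\otimes\delta_\infty$. \qed

\appendix

\section{Estimates for tame trajectories}\label{app:prob}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
(i) Put $V=\sqrt h$, so that $PV\le\sqrt c\,V+\sqrt b$. The martingale differences $\Delta_i=V(x_{i+1})-PV(x_i)$ satisfy
\[
\sum_{i<n}\EE\Delta_i^2\le\sum_{i\le n}P^ih(x)=O(n),\qquad(1-\sqrt c)\sum_{i\le n}V(x_i)\le V(x)+n\sqrt b+\sum_{i<n}\Delta_i.
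\]
Chebyshev's inequality gives the first bound. The second follows from $P^nh(x)\le c^nn+b_1$.

(ii) Consider the induced walk $\xi_i$ on unit covectors, and let $\sigma(f,\xi)=\log|f\xi|$, so that $|\sigma|\le\log\Theta$. Its stationary probability measures satisfy $\int h\le b_1$. Hence they form a compact set on which $\int\sigma$ is continuous. By (E) and the ergodic theorem, this integral is positive for every ergodic stationary measure. So it has a minimum $\chi_0>0$.

Given $\ve>0$, truncate $\sigma$ to a bounded continuous function $g$ with $|\sigma-g|\le\ve V$. Put $\bar g=\int g\,d\mu$. For some $N$,
\begin{equation}\label{eq:drift}
\frac1N\sum_{i<N}P^i\bar g\ge\chi_0-\ve(\sqrt{b_1}+V)\quad\text{everywhere}.
\end{equation}
Otherwise take a point of failure for each $N$. These points have bounded height because $g$ is bounded. The averaged laws of the first $N$ steps then accumulate at a stationary measure with $\int\bar g\le\chi_0-\ve(\sqrt{b_1}+1)$. This contradicts $\int\bar g\ge\chi_0-\ve\sqrt{b_1}$.

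The left side of \eqref{eq:drift} equals $\bar g+P\psi-\psi$ for the bounded function $\psi=\frac1N\sum_{i<N}\sum_{j<i}P^j\bar g$. So it is the conditional mean of the bounded variable $g(\omega_i,\xi_i)+\psi(\xi_{i+1})-\psi(\xi_i)$. By Azuma's inequality, outside an event of exponentially small probability,
\[
\log|f^n\xi|\ge n(\chi_0-\ve\sqrt{b_1}-\ve)-2\ve\sum_{i<n}V(x_i)-O(1).
\]
For small $\ve$ and large $n$, this is at least $\chi_0n/2$ on tame trajectories.
\end{proof}

\section{An inverse lemma for entropy}\label{app:inv}

Let $\R^d=\prod\R^{d_i}=E\oplus F$, where $E$ and $F$ are products of complementary sets of factors. We write $i\in E$ or $j\in F$ for the corresponding indices. A random vector is written $X=(X_i)=(Y,Z)$.

\begin{lemma}[Independence under shears]\label{lem:inv}
Fix $\ve>0$, $p$ and $K$. Let $m$ be large in terms of $\ve$, and let $m'$ be large in terms of $\ve,p,K,m$. Then there are $q\in\mathbb N$ and $\delta>0$ such that the following holds for all large $N$.

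Let $\Lambda_1,\dots,\Lambda_p\colon F\to E$ satisfy $K^{-1}\le\sum\Lambda_l\Lambda_l^*\le K$. Let $X$ be a bounded random vector such that, for some integer $t_1$,
\[
\sT(X,t_1)\le\delta N,\qquad\sI\bigl([Y-\Lambda_lZ]_{t_1};[Z]_{t_1}\bigr)\le\delta N\quad(l\le p).
\]
If $t$ is a uniform integer in $[t_1-N,t_1)$, then with probability $1-O(\ve)$,
\[
\sum_{i\in E}\kappa(X_i;t,m')\le\ve\qquad\text{or}\qquad\sum_{j\in F}\kappa(X_j;t+q,m)\ge1-\ve.
\]
The constant in $O(\ve)$ is absolute.
\end{lemma}

\begin{proof}
Write $\sH_t(V)=\sH([V]_t)$ and $\sH_{t,m'}=\sH_{t+m'}-\sH_t$. The latter is concave in the law of $V$, and changes by $O(1)$ under translations and changes of sign.

\emph{The independent case.} Suppose first that the $X_i$ are independent, $X\in[0,1)^d$ and $t_1=N$. The two sums in the conclusion are then $\kappa(Y;t,m')$ and $\kappa(Z;t+q,m)$. The hypothesis gives $\sH_N(Y-\Lambda_lZ)\le\sH_N(Y)+\delta N+O(1)$.

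Take independent copies $Z_{l,r}$ of $Z$, and put $S=\sum_{l\le p}\sum_{r\le4^q}\Lambda_lZ_{l,r}$. For independent discrete variables, the Kaimanovich--Vershik inequality \cite{KV} states that
\[
\sH\Bigl(U+\sum V_r\Bigr)-\sH(U)\le\sum\bigl(\sH(U+V_r)-\sH(U)\bigr).
\]
After rounding to scale $2^{-N}$, it gives $\sH_N(Y-S)\le\sH_N(Y)+p4^q\delta N+O_q(1)$.

For $V=Y$ and $V=Y-S$ we have $\sum_{0\le t<N}\sH_{t,m'}(V)=m'\sH_N(V)+O_{m',q}(1)$. So once $m'$ and $q$ are fixed, for small $\delta$ and large $N$ the mean over $t$ of $\sH_{t,m'}(Y-S)-\sH_{t,m'}(Y)$ is at most $1$. By concavity,
\[
\sH_{t,m'}(Y-S)\ge\max\bigl(\sH_{t,m'}(Y),\sH_{t,m'}(S)\bigr)-O(1).
\]
Hence, for all but $\ve N$ values of $t$,
\begin{equation}\label{eq:sat}
\sH_{t,m'}(Y)\ge\sH_{t,m'}(S)-O(1/\ve).
\end{equation}
Fix such a $t$. Let $\Sigma$ be the mean of the conditional covariance of $2^{t+q}Z$ given $[Z]_{t+q}$.

Suppose that $\Sigma$ has an eigenvalue at most $\ve4^{-m}$. With probability at least $1-\ve$, the vector $Z$ lies within $2^{-t-q-m}$ of an affine hyperplane determined by $[Z]_{t+q}$. This slab meets $O(2^{m(\dim F-1)})$ of the subcubes of level $t+q+m$. Those of conditional probability less than $2^{-m(\dim F-1+\ve)}$ carry mass $O(2^{-\ve m})\le\ve$. So $\kappa(Z;t+q,m)\ge1-\ve$ with probability at least $1-2\ve$.

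Otherwise, condition on all the cubes $[Z_{l,r}]_{t+q}$. Then $2^tS$ is a sum of independent vectors, each with range of diameter $O(2^{-q})$. By the law of large numbers, for large $q$ its covariance lies between $\ve4^{-m}/(2K)$ and $dK$ with probability at least $1-1/m'$. On this event the conditional entropy of $[S]_t$ is at most $C$. By the Berry--Esseen theorem, for large $q$ each value of $[S]_{t+m'}$ has conditional probability at most $C2^{-m'\dim E}$. Here $C$ does not depend on $m'$ or $q$.

Concavity now gives $\sH_{t,m'}(S)\ge m'\dim E-C'$, and \eqref{eq:sat} gives $\EE\,\kappa(Y;t,m')\le C''/m'$. The negative part of $\kappa(Y;t,m')$ has mean $O(1/m')$. So for large $m'$ we have $\kappa(Y;t,m')\le\ve$ with probability at least $1-\ve$. This proves the independent case, with a constant $\delta_1$ in place of $\delta$.

\emph{The general case.} Divide $[t_1-N,t_1)$ into blocks of a large fixed length $N_1$, ignoring a remainder. For a block starting at $t$, let $\theta$ be the law of $X$ given $[X]_t$. Let $\theta'$ be the product of the laws of the $X_i$ given $[X_i]_t$.

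By the chain rule, the mean relative entropy of $\theta$ with respect to $\theta'$, on cubes of level $t+N_1$, is $\sT(X,t+N_1)-\sT(X,t)$. These increments sum to at most $\delta N$. Similarly, the mutual informations of $[Y-\Lambda_lZ]_{t+N_1}$ and $[Z]_{t+N_1}$, conditioned on $([Y-\Lambda_lZ]_t,[Z]_t)$, sum to at most $\delta N$. Conditioning on $[X]_t$ instead changes each by $O(1)$.

Take $\delta$ small in terms of $N_1$. By the inequalities of Markov and Pinsker, two things hold with probability at least $1-\ve$ over the block and the cube $[X]_t$. First, $\theta$ and $\theta'$ are within $1/N_1$ in total variation on cubes of level $t+N_1$. Second, all $p$ mutual informations under $\theta$ are $O(p/\ve)$. Passing from $\theta$ to $\theta'$ then changes them by $O(1)$, so under $\theta'$ they are at most $\delta_1N_1$.

The independent case therefore applies to the rescaled measure $\theta'$, whose coordinates have the same deficiencies as the $X_i$. Except at the last $m+m'+q$ scales of the block, these deficiencies are functions of $[X]_{t+N_1}$. So the conclusion transfers from $\theta'$ to $\theta$, with a loss of probability at most $\ve$ when $N_1$ is large.
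\end{proof}

\begin{thebibliography}{BEFRH26}

\bibitem[AM]{AM} G. Alberti and A. Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016).

\bibitem[BPS]{BPS} L. Barreira, Ya. Pesin and J. Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).

\bibitem[BZ]{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BEFRH25]{BEFRH25} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[BEFRH26]{BEFRH26} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.

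\bibitem[BL]{BL} A. Brown and H. Lee, \emph{Exact dimensionality of hyperbolic stationary measures}, arXiv:2611.41830.

\bibitem[BRH17]{BRH17} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

\bibitem[BRH26]{BRH26} A. Brown and F. Rodriguez Hertz, \emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures}, arXiv:2611.41798.

\bibitem[DPR]{DPR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[DD]{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem[DDZ]{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.

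\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem[Hoc]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem[H\"or]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem[KV]{KV} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, II}, Ann. of Math. 122 (1985).

\bibitem[Mel]{Me} R. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering Theory, Dekker, 1994.

\bibitem[Mur]{Mu} F. Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa 5 (1978).

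\end{thebibliography}

\end{document}
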